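# Type II blow-up for the energy-critical heat equation requires low dimension and a change of sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t=\Delta u+|u|^{4/(n-2)}u$ in $\mathbb R^n$ or in a bounded convex domain. We prove that every finite-time blow-up is of Type I if $n\ge7$, and that the same holds for nonnegative solutions in every dimension $n\ge3$. No symmetry, energy bound or nondegeneracy is assumed. The result is sharp, since sign-changing Type II solutions exist for $3\le n\le6$.

## 1. Introduction

Let $n\ge3$ and $p=\frac{n+2}{n-2}$. Let $\Omega$ be $\mathbb R^n$ or a smooth bounded convex domain. Consider
$$u_t=\Delta u+|u|^{p-1}u\ \text{ in }\Omega\times(0,T),\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in L^\infty(\Omega).\tag{1.1}$$
Blow-up at $T<\infty$ is of *Type I* if $\|u(t)\|_\infty\le C(T-t)^{-1/(p-1)}$, and of *Type II* otherwise.

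Steady states can concentrate in infinite time. This was shown for the ground state $W$ by Cortázar, del Pino and Musso [6], and for non-radial sign-changing steady states by del Pino, Musso, Wei and Zheng [9]. We ask when such concentration is possible in finite time.

**Known results.** For subcritical $p$, blow-up is always of Type I [14, 15]. For critical $p$, Filippas, Herrero and Velázquez [10] predicted sign-changing Type II solutions in low dimensions. These have been constructed for $n=3$ [8], $n=4$ [23], $n=5$ [7] and $n=6$ [16]. Type II blow-up has been excluded in the following cases:

- nonnegative radial solutions ([10] and Matano–Merle [20]);
- $n\ge7$ and data close to $W$ (Collot–Merle–Raphaël [5]);
- $n\ge7$ and $u_0\ge0$ (Wang–Wei [26]);
- radial $\dot H^1$-bounded solutions, for $n\ge7$ (Kim–Merle [18]) and $n=6$ (Jeong–Kim [17]);
- $n\ge7$ and $\dot H^1$-bounded solutions whose bubbles are non-colliding copies of $\pm W$ (Kim–Merle [19]).

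Two problems remained. The first, stated as open in [26], concerns nonnegative solutions for $3\le n\le6$. The second concerns general sign-changing solutions for $n\ge7$. There the bubbles may be arbitrary steady states [1], which are unclassified and possibly degenerate, and they may form towers and clusters. We settle both problems.

**Theorem 1.1.** *Let $u$ solve (1.1) with maximal time $T<\infty$. Assume that*

*(A) $n\ge7$, or (B) $3\le n\le6$ and $u_0\ge0$.*

*Then $\|u(t)\|_\infty\le C(T-t)^{-(n-2)/4}$ for $0<t<T$.*

Write $e(u)=\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}$ and $\mathcal E(u)=\int e(u)$.

**Corollary 1.2.** *Under these hypotheses, $\int_{T/2}^T\int u_t^2=\infty$. If also $u_0\in\dot H^1_0(\Omega)$, then $\mathcal E(u(t))\to-\infty$ and $\|\nabla u(t)\|_2\to\infty$. Thus, under (A) or (B), every $\dot H^1$-bounded solution is global.*

The next corollary shows that infinite-time blow-up, constructed for special data in [6, 9], occurs on every admissible ray of initial data. Let $\mathcal U$ be the set of data whose solution is global and tends uniformly to $0$.

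**Corollary 1.3.** *Let $\Omega$ be bounded and convex. Let $0\not\equiv g\in C^1(\overline\Omega)$ vanish on $\partial\Omega$, with $g\ge0$ if $n\le6$. Put $\alpha^*=\inf\{\alpha>0:\alpha g\notin\mathcal U\}$. Then $0<\alpha^*<\infty$, the solution with datum $\alpha^*g$ is global and classical, and $\|u(t)\|_\infty\to\infty$ as $t\to\infty$.*

Nonnegative threshold solutions were introduced as global weak solutions by Ni, Sacks and Tavantzis [21]. Their regularity was known in the radial case [12], and for $n\ge7$ it follows from [26].

**Method.** Part (A) rests on a localized form of the identity
$$\frac d{dt}\int|x|^2\Big(\frac1n|\nabla u|^2-\frac{n-2}{2n}uu_t\Big)=-\int|x|^2u_t^2 .$$
We show that for $n\ge7$ it prevents a whole cluster from shrinking, whatever the cluster contains. Weighted energy identities were combined with neck estimates by Waldron [25] for the Yang–Mills flow. A related formal conservation law for the parameters of $\pm W$ bubbles is noted in [19].

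Part (B) rests on a second almost-monotone quantity. We write the scaling mode of $W$ as a superposition of heat kernels, and we centre those kernels along the future path of the bubble.

**Conventions.** Put
$$a=\tfrac{n-2}2,\qquad\kappa=(a/2)^{a/2},\qquad\rho(t)=\sqrt{T-t},\qquad\langle x\rangle=(1+|x|^2)^{1/2}.$$
Let $G_\sigma$ be the heat kernel of $\mathbb R^n$, let $G=G_1$, and let $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$. We extend $u$ by zero outside $\Omega$.

Rescaling by $r$ about $(x_0,t_0)$ means passing to $r^au(x_0+rx,t_0+r^2t)$. It preserves the equation and $\iint u_t^2$.

In Sections 2–4, a *solution* is a classical solution on $(0,T)$, with $T<\infty$, that is bounded on $(0,t)$ for each $t<T$. It need not blow up. Constants may depend on $u$.

## 2. Reduction to one point

This section uses the method of Giga and Kohn [13, 14], the point selection of [22], and ε-regularity and tangent-flow ideas from [4, 26].

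### 2.1. The Giga–Kohn energy

For $X=(x_0,t_0)\in\overline\Omega\times[3T/4,T]$ and $T/2\le t<t_0$, set
$$w(y,s)=(t_0-t)^{a/2}u(x_0+\sqrt{t_0-t}\,y,t),\qquad s=-\log(t_0-t).$$
Then $w_s=G^{-1}\operatorname{div}(G\nabla w)-\frac a2w+|w|^{p-1}w$. The energy $E_X=\int(e(w)+\frac a4w^2)G$ satisfies [14]
$$\mathcal D:=-\frac{dE_X}{ds}=\int w_s^2G+\frac14\int_\partial(y\cdot\nu)|\nabla w|^2G.\tag{2.1}$$
Here $\int_\partial$ is taken over the rescaled boundary, where $y\cdot\nu\ge0$ by convexity. Testing the equation with $wG$ gives
$$\int ww_sG=\int\Big(|w|^{p+1}-|\nabla w|^2-\frac a2w^2\Big)G=-2E_X+\frac2n\int|w|^{p+1}G.\tag{2.2}$$
Since $\int w^2G$ cannot blow up at a finite $s$, Jensen's inequality yields, uniformly in $X$,
$$\Big(\int w^2G\Big)^{\frac{p+1}2}\le nE_X\le C,\qquad\int(|\nabla w|^2+|w|^{p+1})G\le C(1+\mathcal D^{1/2}).\tag{2.3}$$
Hence, for all $x$, all $t\ge3T/4$ and all $r\le\rho(t)$,
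$$\int_{B_r(x)}u(t)^2+\iint_{Q_r(x,t)}(|\nabla u|^2+|u|^{p+1})\le Cr^2.\tag{2.4}$$

Testing with $|y|^2wG$ gives
$$\int|y|^2ww_sG=\int|y|^2(|w|^{p+1}-|\nabla w|^2)G+n\int\Big(1-\frac{|y|^2}4\Big)w^2G.\tag{2.5}$$
Now test with $(y\cdot\nabla w)G$, add $a$ times (2.2), and subtract $\frac a{2n}$ times (2.5). Because $p$ is critical, this leaves
$$\frac1{2n}\int|y|^2|\nabla w|^2G=\frac12\int_\partial(y\cdot\nu)|\nabla w|^2G-\int w_s\Big(y\cdot\nabla w+aw-\frac a{2n}|y|^2w\Big)G.$$
Integrating $\operatorname{div}(|y|^2y\,w^2G)$ gives $\int|y|^4w^2G\le C\int(|y|^2|\nabla w|^2+w^2)G$. Therefore
$$\int|y|^2|\nabla w|^2G\le C(\mathcal D+\mathcal D^{1/2}),\qquad\int|y|^4w^2G\le C(1+\mathcal D).\tag{2.6}$$

Let $w_k$ be any sequence of time slices, possibly with different centres, along which $\mathcal D\to0$. By (2.3) and (2.6), a subsequence converges in $L^2(\langle y\rangle^2G)$ to a constant $b$. By (2.2),
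$$nE=\int|w_k|^{p+1}G+o(1)=\int|\nabla w_k|^2G+\frac a2b^2+o(1).\tag{2.7}$$

### 2.2. Concentration

**Lemma 2.1.** *Let $t$ be close to $T$ and let $\mu=|u(x,t)|^{-1/a}\le\rho(t)$. There are $(x',t')\in Q_{2\mu}(x,t)$ and $\lambda\le\mu$ such that $\int_{B_\lambda(x')}u(t')^2\ge c\lambda^2$. Consequently $E_{(x',t'+\lambda^2)}\ge c$ at all times up to $t'$.*

*Proof.* If $|u|>2^a\mu^{-a}$ somewhere in $Q_\mu(x,t)$, move to that point and repeat. Each step at least halves $\mu$, so the process stops. At the final point, $|u(x',t')|=\lambda^{-a}$ and $|u|\le2^a\lambda^{-a}$ on $Q_\lambda(x',t')$. The parabolic gradient estimate gives the first claim. The second follows from (2.3) and (2.1). ∎

**Lemma 2.2.** *For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. If $r^2\le T-t\le\varepsilon'$ and*
$$\iint_{Q_r(x,t)}(|\nabla u|^2+r^{-2}u^2)\le\varepsilon'r^2,$$
*then $|u(x,t)|<\varepsilon r^{-a}$.*

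*Proof.* Otherwise there are rescalings $u_k$ with $u_k,\nabla u_k\to0$ in $L^2(Q_1)$ and $|u_k(0,0)|\ge\varepsilon$. Parabolic regularity forces $\sup_{Q_{1/4}}|u_k|\to\infty$. Lemma 2.1 gives points $(x_k,t_k)\in Q_{1/2}$ and scales $\lambda_k\to0$.

Average its energy bound over $[t_k-2\delta^2,t_k-\delta^2]$ and drop the negative term:
$$c\le C\delta^{-2}\int_{t_k-2\delta^2}^{t_k-\delta^2}\!\int(|\nabla u_k|^2+\delta^{-2}u_k^2)\,e^{-|x-x_k|^2/12\delta^2}.$$
The part over $B_1$ tends to $0$. The rest is at most $Ce^{-c/\delta^2}$, by (2.4) on balls of radius $\delta$. This is impossible for small $\delta$. ∎

**Lemma 2.3.** *Let $X=(x_0,T)$.*

*(i) There is $w_\infty\in\{0,\pm\kappa\}$ such that $w(s)\to w_\infty$ in $L^2_{loc}(\mathbb R^n)$ and locally uniformly in $\mathbb R^n\setminus\{0\}$.*

*(ii) Let $I_k$ be time intervals tending to $T$, with $\sup_{I_k}\rho\le C\inf_{I_k}\rho$, and let $r_k\le\inf_{I_k}\rho$. Then $\int_{I_k}\int_{B_{r_k}(x_0)}u_t^2$ is bounded. It tends to $0$ if $r_k=o(\inf_{I_k}\rho)$.*

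*(iii) If $w_\infty\ne0$, then $\int_{T/2}^T\int u_t^2=\infty$.*

*Proof.* Since $\mathcal D$ is integrable, (2.6) gives $\int_s^{s+1}\int(w_s^2+|y|^2|\nabla w|^2)G\to0$. By (2.3), time translates of $w$ subconverge to constants in $C_{loc}(\mathbb R;L^2_{loc})$ and in $L^p_{loc}$. These constants solve the equation if $x_0\in\Omega$, and they vanish if $x_0\in\partial\Omega$. By continuity in $s$, the limit is unique.

Away from $y=0$, apply Lemma 2.2 with $r=\delta\rho$. The integral there is at most $(C\delta^{n-2}+o(1))r^2$. So $w$ is locally bounded away from $0$, and (i) follows.

Finally, $u_t^2\,dx\,dt=(w_s+\frac a2w+\frac12y\cdot\nabla w)^2\,dy\,ds$. Its integral over $B_\delta\times[s,s+1]$ tends to $|B_\delta|(aw_\infty/2)^2$. This gives (ii) and (iii). ∎

Call $u$ *tame at $x_0$* if, for $X=(x_0,T)$, the function $w$ remains bounded on $B_1$ as $s\to\infty$. In that case $\nabla w$ is bounded near $0$, so (2.6) and (2.7) give
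$$n\lim_{t\to T}E_{(x_0,T)}=\frac a2w_\infty^2\le(a/2)^{n/2}.\tag{2.8}$$

**Proposition 2.4.** *Suppose that all solutions, or all nonnegative solutions, are tame at every point of $\overline\Omega$. Then each solution in that class satisfies $|u|\le C\rho^{-a}$.*

*Proof.* Otherwise Lemma 2.1 gives $t_k\to T$, points $x_k$ and scales $\lambda_k=o(\rho(t_k))$ such that $E_{X_k}\ge c$ up to time $t_k$, where $X_k=(x_k,t_k+\lambda_k^2)$.

*Lower bound.* Consider the radii $(t_k+\lambda_k^2-t)^{1/2}$ between $\lambda_k$ and $\sqrt{\lambda_k\rho(t_k)}$. They fill an $s$-interval whose length tends to infinity. Choose slices $w_k$ in it with $\mathcal D\to0$.

By (2.4), $\int_{B_R}w_k^2\le CR^2$ for each fixed $R$ and large $k$. Hence $b=0$ in (2.7). By (2.5)–(2.7), along a subsequence, both $|\nabla w_k|^2dy$ and $|w_k|^{p+1}dy$ converge to $\mu\delta_0$, where $\mu G(0)=\lim nE>0$.

The Sobolev inequality for $\chi w_k$ gives $\mu\ge S^{n/2}$. Here $S=\pi n(n-2)(\Gamma(n/2)/\Gamma(n))^{2/n}$ is the best constant [24]. Thus
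$$\lim nE\ge(a/2)^{n/2}\,\frac{n^{n/2}\Gamma(n/2)}{\Gamma(n)}>(a/2)^{n/2},\tag{2.9}$$
because $(\log\Gamma)'(x)<\log x$.

*Upper bound.* If $\Omega$ is bounded, assume $x_k\to x_0$ and put $\tilde u=u$. If $\Omega=\mathbb R^n$, let $\tilde u$ be a locally $C^1$ subsequential limit of $u(\cdot+x_k,\cdot)$, and put $x_0=0$. In both cases $\tilde u$ belongs to the given class.

At each fixed time $t<T$, $E_{X_k}$ converges to the energy of $\tilde u$ centred at $(x_0,T)$. Monotonicity and (2.8) now contradict (2.9). ∎

It remains to prove tameness. From now on $x_0=0$.

## 3. Dimensions $n\ge7$

### 3.1. The moment identity

The equation gives
$$\partial_te=\operatorname{div}(u_t\nabla u)-u_t^2,\qquad\operatorname{div}(\nabla u\otimes\nabla u-e\,\mathrm{Id})=u_t\nabla u,$$
$$e=\frac1n|\nabla u|^2-\frac anuu_t+\frac a{2n}\Delta(u^2).$$
For a smooth compactly supported vector field $\mathbf b$, it follows that
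$$\begin{aligned}\int u_t\Big(\mathbf b\cdot\nabla u+\frac anu\operatorname{div}\mathbf b\Big)={}&\int\Big[\frac{\operatorname{div}\mathbf b}n|\nabla u|^2-D\mathbf b(\nabla u,\nabla u)+\frac a{2n}u^2\Delta\operatorname{div}\mathbf b\Big]\\&+\frac12\int_{\partial\Omega}|\nabla u|^2\,\mathbf b\cdot\nu.\end{aligned}\tag{3.1}$$
The square bracket vanishes wherever $\mathbf b$ is a conformal Killing field. For $\varphi\in C_c^\infty(\mathbb R^n)$, put
$$I=\int\Big(\varphi e-\frac a{2n}u^2\Delta\varphi\Big)=\frac1n\int\varphi|\nabla u|^2-\frac an\int\varphi uu_t.\tag{3.2}$$
Differentiating the first expression gives
$$I'=-\int\varphi u_t^2-\int u_t\Big(\nabla\varphi\cdot\nabla u+\frac anu\Delta\varphi\Big).$$
Take $\varphi=|x|^2\chi(x/r)$ and use (3.1) with $\mathbf b=\nabla\varphi$. We obtain
$$|I'|\le\int\varphi u_t^2+C\int_{r\le|x|\le2r}\Big(|\nabla u|^2+\frac{u^2}{r^2}\Big)+C\int_{\partial\Omega\cap B_{2r}}|x\cdot\nu|\,|\nabla u|^2.\tag{3.3}$$

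### 3.2. Necks

Fix $\delta=\frac18$, and fix $\varepsilon>0$ by $\varepsilon^{p-1}=\frac18$.

**Lemma 3.1.** *Suppose $|u|\le\varepsilon|x|^{-a}$ on $\{\ell\le|x|\le\sqrt\tau\}\times[t_1-\tau,t_1]$. Then, on the same annulus and for $t\in[t_1-\tau/2,t_1]$,*
$$|u|\le C\ell^{a-\delta}|x|^{2-n+\delta}+C\tau^{-(a-\delta)/2}|x|^{-\delta}.\tag{3.4}$$
*At time $t_1$,*
$$|u|+|x||\nabla u|\le C\ell^{a-\delta}|x|^{2-n+\delta}\qquad\text{for }2\ell\le|x|\le(\ell^2\tau)^{1/4}.\tag{3.5}$$

*Proof.* In this region $|u|$ is a subsolution for $\partial_t-\Delta-\frac18|x|^{-2}$, and $|x|^{2-n+\delta}$ is a supersolution. Consider also
$$\Psi=|x|^{-\delta}(|x|^2+t-t_1+\tau)^{-(a-\delta)/2}.$$
The function $m=-x\cdot\nabla\log\Psi$ lies in $[\delta,a]$ and is nondecreasing in $|x|$. Hence
$$\frac{|x|^2(\partial_t-\Delta)\Psi}\Psi=m(n-2-m)+x\cdot\nabla m-\frac{m-\delta}2\ge a\delta\ge\frac18 .$$
So $\Psi$ is a supersolution too. The first barrier controls the inner boundary, and $\Psi$ controls the initial and outer boundaries. Comparison gives (3.4).

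In the range of (3.5) the first term of (3.4) dominates. The gradient estimate on $Q_{|x|/2}(x,t_1)$ completes the proof. ∎

### 3.3. Proof of tameness

Fix $\theta\in(0,1)$ with $2\kappa\theta^a<\varepsilon$. Define the radius of the cluster by
$$\ell(t)=\max\{|x|:\ |x|\le\theta\rho(t),\ |x|^a|u(x,t)|\ge\varepsilon\},$$
with $\ell(t)=0$ if this set is empty. It is upper semicontinuous, and $\ell=o(\rho)$ by Lemma 2.3(i).

Suppose $\ell\equiv0$ near $T$. Let the inner radius tend to $0$ in (3.4), with $\tau=\theta^2\rho(t_1)^2$. This gives $|w|\le C|y|^{-1/8}$ on $B_\theta$. Then $|w|^p$ is bounded in $L^n(B_\theta)$, and linear parabolic regularity shows that $u$ is tame.

We may therefore assume that $\ell>0$ at times arbitrarily close to $T$, and seek a contradiction. Fix a small $\eta\in(0,\frac12)$. Constants without a subscript $\eta$ are independent of $\eta$.

**Step 1: choice of time intervals.** For large $j$ let
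$$t_j=\max\{t<T:\ell(t)\ge\eta^j\},\qquad d_j=T-t_j.$$
The $t_j$ are nondecreasing and tend to $T$. Also $d_j\eta^{-2j}\to\infty$. We claim that, along some sequence $j\to\infty$,
$$d_{j+1}\ge\eta^2d_j,\qquad t_{j+1}-t_j\le t_j-t_{j-1},\qquad(t_j-t_{j-1})\eta^{-2j}\to\infty.\tag{3.6}$$

The first inequality holds infinitely often. If it also fails infinitely often, choose $j$ such that it holds at $j$ and fails at $j-1$. Then $t_j-t_{j-1}\ge d_j$, which gives (3.6).

Otherwise it holds for all large $j$. The sequence $(t_i-t_{i-1})\eta^{-2i}$ is unbounded, because $d_i\eta^{-2i}\to\infty$. Take $i$ for which it is large, and let $j\ge i$ maximize $t_j-t_{j-1}$. This again gives (3.6).

Rescale by $\eta^j$ about $(0,t_j)$ and keep the name $u$. Let $t^+\ge0$ be the image of $t_{j+1}$, and put
$$\tau=\frac{\theta^2}4\eta^{-2j}\min(t_j-t_{j-1},d_{j+1})\to\infty .$$
Then $t^+\le C_\eta\tau$. The bound $|u|\le\varepsilon|x|^{-a}$ holds on both of the sets
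$$\{\eta^{-1}\le|x|\le\sqrt\tau\}\times[-3\tau,t^++3\tau],\qquad\{\eta\le|x|\le\sqrt\tau\}\times[t^+,t^++3\tau].\tag{3.7}$$
On the longer interval, the original $T-t$ lies between $d_{j+1}/4$ and $2d_j$. So Lemma 2.3(ii) gives, over that interval,
$$\iint_{B_{\sqrt\tau}}u_t^2\le C_\eta,\qquad\iint_{B_{2/\eta}}u_t^2\to0.\tag{3.8}$$

Put $\mathcal J=[-\tau,t^++2\tau]$ and $r=\tau^{2/9}$. From (3.5), (2.4) and $n\ge7$ we get
$$\sup_{\mathcal J}\int_{B_{4r}}\langle x\rangle^2u^2\le C_\eta,\qquad\int_{\mathcal J}\int_{B_{4r}}|x|^2|\nabla u|^2\le C_\eta\tau,\tag{3.9}$$
$$\sup_{\mathcal J}\int_{r/2\le|x|\le4r}\Big(|\nabla u|^2+\frac{u^2}{r^2}\Big)\le C_\eta r^{-19/4}=o(\tau^{-1}).\tag{3.10}$$

**Step 2: weighted dissipation.** The function $z=u_t$ solves $z_t=\Delta z+p|u|^{p-1}z$ with zero boundary values. Let
$$\omega=\min(|x|,r)^2\,(1-\chi(\eta x))\,\chi(2x/\sqrt\tau)\,\psi(t),$$
where $\psi$ rises linearly from $0$ to $1$ on $[-2\tau,-\tau]$ and then stays equal to $1$. Then
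$$\frac12\frac d{dt}\int\omega^2z^2+\int|\nabla(\omega z)|^2=\int\big(|\nabla\omega|^2+\omega\omega_t+p|u|^{p-1}\omega^2\big)z^2 .$$
By (3.7), the coefficient on the right is at most
$$5\,\frac{\omega^2}{|x|^2}+C_\eta\mathbf 1_{B_{2/\eta}}+C\frac{r^4}\tau\mathbf 1_{B_{\sqrt\tau}}.$$
Hardy's inequality gives $\int|\nabla(\omega z)|^2\ge a^2\int\omega^2z^2/|x|^2$, and $a^2\ge\frac{25}4>5$. Integrate in time, using (3.8) and $r^4/\tau\to0$. This gives
$$\int_{\mathcal J}\int_{B_{4r}}|x|^2u_t^2\to0.\tag{3.11}$$

**Step 3: $\int_{\mathcal J}|I'|\to0$.** The first two terms in (3.3) are controlled by (3.11) and (3.10).

The boundary term occurs only if $0\in\partial\Omega$. On the rescaled boundary, $|x\cdot\nu|\le C\eta^j|x|^2$. Let $\nu_0$ be the outer normal at $0$, and apply (3.1) to
$$\mathbf b=\big(|x|^2\nu_0-2(x\cdot\nu_0)x\big)\chi(x/2r).$$
This field is conformal Killing in $B_{2r}$. Since $\eta^jr\to0$, it satisfies $\mathbf b\cdot\nu\ge\frac12|x|^2\chi(x/2r)$ on the boundary. Cauchy–Schwarz and (3.9)–(3.11) give
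$$\int_{\mathcal J}\int_{\partial\Omega\cap B_{2r}}|x|^2|\nabla u|^2=o(\sqrt\tau).$$
As $\eta^j\sqrt\tau$ is bounded, the boundary term in (3.3) has time integral $o(1)$.

**Step 4: contradiction.** Let $H(t)=\int\varphi|\nabla u|^2$. By (3.9) and (3.11), the mean of $\int\varphi uu_t$ over any subinterval of $\mathcal J$ of length at least $\eta^2$ is $o(1)$. By (3.2) and Step 3, the means of $H$ over any two such intervals differ by $o(1)$.

At time $0$ there is a point $x$ with $1\le|x|\le\eta^{-1}$ and $|u(x,0)|\ge\varepsilon|x|^{-a}$. Apply Lemma 2.2 there, with radius $|x|/2$ and threshold $2^{-a}\varepsilon$. It shows that the mean of $\int_{B_{2/\eta}}(|y|^2|\nabla u|^2+u^2)\,dy$ over $[-|x|^2/4,0]$ is at least $c$.

Now use the inequality $\int f^2\le\frac4{n^2}\int|y|^2|\nabla f|^2$ for $f=u\chi(2y/r)$, together with (3.10). The mean of $H$ over this interval is then at least $c-o(1)$.

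On $[t^++\tau,t^++\tau+4\eta^2]$, estimate (3.5) holds with $\ell=\eta$, by the second set in (3.7). Together with (2.4) on $B_{2\eta}$, it bounds the mean of $H$ there by $C\eta^2$.

Hence $c\le C\eta^2$, which is false for small $\eta$. So $u$ is tame, and Proposition 2.4 proves Theorem 1.1(A). ∎

## 4. Nonnegative solutions for $3\le n\le6$

Let $u\ge0$, and note that $p\ge2$. In a bounded convex domain, a nonnegative solution stays bounded near $\partial\Omega$ up to time $T$ (Friedman–McLeod [11]). So we may assume $0\in\Omega$. Suppose that $u$ is not tame at $0$.

Put
$$W=[n(n-2)]^{a/2}\langle x\rangle^{2-n},\qquad V=pW^{p-1},\qquad L=\Delta+V,$$
$$Z_0=-aW-x\cdot\nabla W,\qquad Z_i=\partial_iW\quad(1\le i\le n).$$
Thus $Z_0$ is a positive multiple of $(|x|^2-1)\langle x\rangle^{-n}$. We use two classical facts.

- Every nonzero nonnegative finite-energy solution of $\Delta U+U^p=0$ in $\mathbb R^n$ is a rescaled translate of $W$ [3].
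- The kernel of $L$ in $\dot H^1$ is spanned by $Z_0,\dots,Z_n$ [2].

### 4.1. Bubble trajectories

**Lemma 4.1.** *There are $J\ge1$ and $C^1$ curves $(\lambda_j,\xi_j)$, $1\le j\le J$, defined for $t$ near $T$, with the following properties. Write $v_j=\lambda_j^au(\xi_j+\lambda_j\,\cdot,t)$.*

*(a) As $t\to T$, $\lambda_j+|\xi_j|=o(\rho)$ and $v_j\to W$ in $L^2_{loc}$. Also $\int(v_j-W)\chi Z_i=0$ for $0\le i\le n$.*

*(b) $|\dot\lambda_j|+|\dot\xi_j|\le C\|u_t\|_{L^2(B_{2\lambda_j}(\xi_j))}$.*

*(c) Suppose $t_k\to T$, $r_k+|x_k|=o(\rho(t_k))$ and $\int_{B_{r_k}(x_k)}u(t_k)^2\ge cr_k^2$. Then, along a subsequence, some $j$ satisfies $\lambda_j(t_k)+|\xi_j(t_k)-x_k|=O(r_k)$.*

*Proof.* Rescale by $r_k$ about $(x_k,t_k)$, where $t_k\to T$ and $r_k+|x_k|=o(\rho(t_k))$. By (2.4) and Lemma 2.3(ii), the rescalings subconverge in $C_{loc}(\mathbb R;L^2_{loc})$ to a finite-energy steady state. This limit is $0$ or a rescaled translate of $W$.

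Call $(\lambda,\xi)$ a *bubble at time $t$* if $v=\lambda^au(\xi+\lambda\,\cdot,t)$ satisfies
$$\lambda+|\xi|\le\rho(t),\qquad\|v-W\|_{L^2(B_2)}\le\varepsilon_0,\qquad\int(v-W)\chi Z_i=0\quad(0\le i\le n).$$
The derivative of the last $n+1$ expressions in $(\lambda,\xi)$ is $\lambda^{-1}$ times a matrix that depends continuously on $v\in L^2(B_2)$. At $v=W$ this matrix is $(\int\chi Z_iZ_l)$, up to the sign of one column, so it is invertible. Choose $\varepsilon_0$ so small that:

- the matrix stays uniformly invertible;
- no constant function is $\varepsilon_0$-close to $W$;
- $W$ is the only rescaled translate of $W$ satisfying the last two conditions.

Take any sequence of bubbles with $t\to T$. If $\lambda+|\xi|\ge c\rho$ along a subsequence, Lemma 2.3(i) makes $v$ subconverge to a constant, which is excluded. Hence $\lambda+|\xi|=o(\rho)$, and then $v\to W$ by the first paragraph. In particular both inequalities in the definition are strict for $t$ near $T$.

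By the implicit function theorem, the set of bubbles is locally a $C^1$ graph over $t$. It is compact over compact time intervals, since $u$ is bounded there. So it is a finite covering of an interval $[t_*,T)$, that is, a finite union of curves. This proves (a). Differentiating the orthogonality conditions gives (b).

In (c) the limit is nonzero, so the inverse function theorem produces a bubble with the stated parameters. Finally, $u$ is not tame, so Lemmas 2.3(i) and 2.1 give a sequence as in (c). Hence $J\ge1$. ∎

For a constant $R\ge4$ to be fixed later, put $d(t)=\sum_j\|u_t\|_{L^2(B_{R\lambda_j}(\xi_j))}$. By Lemma 2.3(ii),
$$\int_t^{T-(T-t)/4}d^2\to0\qquad(t\to T).\tag{4.1}$$
Use (b) and (4.1) when $T-s\ge(T-t)/4$, and (a) otherwise. This gives, uniformly for $t<s<T$,
$$|\lambda_j(s)-\lambda_j(t)|+|\xi_j(s)-\xi_j(t)|=o(\sqrt{s-t})\qquad(t\to T).\tag{4.2}$$

### 4.2. The functional

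Define
$$K(\sigma)=\Big(1-\frac1{(n-2)\sigma}\Big)e^{-1/4\sigma},\qquad f_0=K,\quad f_1=2\sigma K',\quad f_2=K',$$
and put $\bar\zeta_l=\int_0^\infty f_l(\sigma)G_\sigma\,d\sigma$. A Gamma integral computes $\bar\zeta_0$. Scaling and an integration by parts then give the other two:
$$\bar\zeta_0=c_nZ_0\ \ (c_n>0),\qquad\bar\zeta_1=(n-2+x\cdot\nabla)\bar\zeta_0,\qquad\bar\zeta_2=-\Delta\bar\zeta_0=V\bar\zeta_0.\tag{4.3}$$

Put $\gamma=\int W\bar\zeta_1$, which converges because $\bar\zeta_1=O(\langle x\rangle^{-n})$. For $n\ge5$ we have $\int WZ_0=\|W\|_2^2$, and hence $\|Z_0\|_2\ge\|W\|_2$. Therefore
$$\int W\bar\zeta_0>0,\qquad\gamma=c_n\big(\|Z_0\|_2^2-(2-a)\|W\|_2^2\big)>0\qquad(n=5,6).\tag{4.4}$$

Let $\beta(t)=(T-t)^{-1/2}$ if $n=3$, and $\beta=1$ otherwise. Let $\Phi(\lambda)=\frac\gamma{2-a}\lambda^{2-a}$ if $n\le5$, and $\Phi(\lambda)=\gamma\log\lambda$ if $n=6$. Define $F=\sum_jF_j$, where
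$$F_j(t)=\int_t^T\beta(s)\,K\Big(\frac{s-t}{\lambda_j(t)^2}\Big)\,\big(G_{s-t}*u(t)\big)(\xi_j(s))\,ds+\beta(t)\Phi(\lambda_j(t)).\tag{4.5}$$

Fix $j$ and $t$, and drop the index $j$ from the following quantities:
$$\tau=\frac{T-t}{\lambda^2},\qquad y(\sigma)=\frac{\xi(t+\lambda^2\sigma)-\xi(t)}\lambda,\qquad\hat\beta(\sigma)=\frac{\beta(t+\lambda^2\sigma)}{\beta(t)},$$
$$\zeta_l(x)=\int_0^\tau\hat\beta(\sigma)f_l(\sigma)\,G_\sigma(x-y(\sigma))\,d\sigma.$$
As $t\to T$ we have $\tau\to\infty$, and (4.2) gives $|y(\sigma)|=o(\sqrt\sigma)$ uniformly. In these variables
$$F_j=\beta\lambda^{2-a}\int v\zeta_0+\beta\Phi(\lambda).$$
In $\mathbb R^n$ we have $\partial_t(G_{s-t}*u(t))=G_{s-t}*u(t)^p$. Consequently
$$F_j'=\beta\lambda^{-a}A+\beta'\Phi(\lambda)+O(e^{-c/(T-t)}),\tag{4.6}$$
where
$$A=\int(v^p\zeta_0-v\zeta_2)-\lambda\dot\lambda\Big(\int v\zeta_1-\gamma\Big).$$
The exponential term is the flux through $\partial\Omega$, where $\partial_\nu u$ is bounded. It is absent if $\Omega=\mathbb R^n$.

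Put $P=B_{\sqrt\tau}$ and
$$Y=\int_0^{\tau/2}|y(\sigma)|^2(1+\sigma)^{-n/2-1}d\sigma=o(1).$$

**Lemma 4.2.** *For $t$ near $T$ and $l=0,1,2$:*

*(i) On $P$, $|\zeta_l|\le C\langle x\rangle^{2-n-2l}$ and $|\zeta_l-\bar\zeta_l|\le C\langle x\rangle^{-2l}\big(\tau^{-a}+Y^{1/2}\langle x\rangle^{-a}\big)$.*

*(ii) On $P\setminus B_2$, $\zeta_0\ge c\langle x\rangle^{2-n}$.*

*(iii) Outside $P$, $0<\zeta_0\le C\tau^{-a}e^{-|x|^2/5\tau}$ and $|\zeta_l|\le C\tau^{-l}\zeta_0$.*

*Proof.* We have $|f_l|\le C(1+\sigma)^{-l}e^{-1/8\sigma}$, $\hat\beta\ge1$ and $\int_0^\tau\hat\beta\le2\tau$. Since $|y|\le\sqrt\sigma$,
$$c\sigma^{-n/2}e^{-|x|^2/3\sigma}\le G_\sigma(x-y)\le C\sigma^{-n/2}e^{-|x|^2/5\sigma}.$$
In particular $|f_l|G_\sigma(x-y)\le C(\sigma+\langle x\rangle^2)^{-n/2-l}$. This gives the first bound in (i).

For the second bound, the range $\sigma>\tau/2$ contributes $O(\tau^{-a-l})$ to both $\zeta_l$ and $\bar\zeta_l$. On $\sigma<\tau/2$, replacing $\hat\beta$ by $1$ matters only for $n=3$. Then $|\hat\beta-1|\le C\sigma/\tau$, so the cost is $O(\tau^{-1/2}\langle x\rangle^{-2l})$. Replacing $y$ by $0$ costs at most
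$$C\langle x\rangle^{-2l}\int_0^{\tau/2}|y|\,(\sigma+\langle x\rangle^2)^{-\frac{n+1}2}d\sigma\le C\langle x\rangle^{-2l-a}Y^{1/2},$$
by Cauchy–Schwarz.

For (ii), note that $K\ge0$ on $[1,\infty)$ and $K\ge c$ on $[2,\infty)$. The range $\sigma\le1$ contributes $O(e^{-|x|^2/5})$. The range $|x|^2/2\le\sigma\le|x|^2$ contributes at least $c|x|^{2-n}$. This proves (ii) for large $|x|$. For bounded $|x|\ge2$, use (i) and $\bar\zeta_0>0$.

For (iii), let $|x|^2\ge\tau$. The range $\sigma\ge\tau/2$ contributes at least $c\tau^{-a}e^{-2|x|^2/3\tau}$ to $\zeta_0$, which dominates the negative part. The range $\sigma\le\tau/4$ contributes $O(\tau^{-a-l}e^{-4|x|^2/5\tau})$ to $\zeta_l$. On $\sigma\ge\tau/4$ we have $|f_l|\le C\tau^{-l}K$. These facts and the Gaussian upper bound give (iii). ∎

### 4.3. A lower bound for $A$

Put $\phi=v-W$ and $N=v^p-W^p-V\phi$. Since $p\ge2$ and $v\ge0$, we have $N\ge W^{p-2}\phi^2$. Hence
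$$\mathcal N:=\int_PN\langle x\rangle^{2-n}\ge c\int_P\langle x\rangle^{-4}\phi^2.\tag{4.7}$$
Let $m=\int v|\zeta_0|$ if $n\le5$, and $m=1$ if $n=6$. In all cases $m\ge c$. For $n=3,4$ we have $m\to\infty$, because $\int W|Z_0|=\infty$.

**Lemma 4.3.** *With constants independent of $R$,*
$$A\ge c\,\mathcal N-C\int_{B_2}N-C\lambda^2d^2m-CY-\mathcal R,$$
*where $\mathcal R=o(\tau^{-a})$ if $n=3$, and $\mathcal R=O(\tau^{-a})$ if $n\ge4$.*

*Proof.* Write $A=A_1+\dots+A_5$, where
$$A_1=\int_PN\zeta_0,\qquad A_2=\int_P\phi(V\zeta_0-\zeta_2),\qquad A_3=\int_P(W^p\zeta_0-W\zeta_2),$$
$$A_4=-\lambda\dot\lambda\Big(\int_Pv\zeta_1-\gamma\Big),\qquad A_5=\int_{P^c}(v^p\zeta_0-v\zeta_2-\lambda\dot\lambda\,v\zeta_1).$$

*The term $A_1$.* Lemma 4.2 gives $A_1\ge c\mathcal N-C\int_{B_2}N$.

*The term $A_2$.* Use $V\bar\zeta_0=\bar\zeta_2$, Lemma 4.2(i) and (4.7):
$$|A_2|^2\le C\mathcal N\int_P\langle x\rangle^{-4}\big(\tau^{-2a}+Y\langle x\rangle^{-2a}\big)\le C\mathcal N\big(Y+o(\tau^{-a})\big).$$

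*The term $A_3$.* By Lemma 4.2(iii), extending the integral to $\mathbb R^n$ costs $O(\tau^{-n/2})$. The extended integral equals $\int_0^\tau\hat\beta\,\Xi(\sigma,y(\sigma))\,d\sigma$, where
$$\Xi(\sigma,\cdot)=K\,G_\sigma*W^p-K'\,G_\sigma*W=-\partial_\sigma(K\,G_\sigma*W).$$
The function $\Xi$ is radial in $y$, and $|\nabla_y^2\Xi|\le C(1+\sigma)^{-n/2-1}$. So replacing $y$ by $0$ costs $O(Y)+o(\tau^{-a})$. Since $\int_0^\infty\Xi(\sigma,0)\,d\sigma=0$, what remains is
$$\int_0^\infty\big(\hat\beta\,\mathbf 1_{\sigma<\tau}-1\big)\,\Xi(\sigma,0)\,d\sigma .$$
The function $\sigma^{n/2}\Xi(\sigma,0)$ is bounded and has a limit as $\sigma\to\infty$. So this integral is $O(\tau^{-a})$. For $n=3$ it is $o(\tau^{-1/2})$, by dominated convergence and the identity
$$\int_0^1\big((1-s)^{-1/2}-1\big)s^{-3/2}\,ds=2=\int_1^\infty s^{-3/2}\,ds.$$

*The term $A_4$.* Lemma 4.2(i) gives
$$\Big|\int_Pv\zeta_1-\gamma\Big|\le C\int_P|\phi|\langle x\rangle^{-n}+CY^{1/2}+C\tau^{-a}\log\tau .$$
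We claim that
$$\int_P|\phi|\langle x\rangle^{-n}\le C\,m^{1/2}(\mathcal N+\tau^{-n/2})^{1/2}.\tag{4.8}$$
For $n\ge5$ this is Cauchy–Schwarz, since $\langle x\rangle^{4-2n}$ is integrable.

For $n\le4$, let $\Sigma=\{x\in P:v<W/2\}$. On $P\setminus\Sigma$, Cauchy–Schwarz still suffices, because $\int_{P\setminus\Sigma}\langle x\rangle^{4-2n}\le Cm$. On $\Sigma$ we have $W/2\le|\phi|\le W$. Hence
$$q:=\tau^{-n/2}+\int_\Sigma\langle x\rangle^{-2n}\le C(\mathcal N+\tau^{-n/2}).$$
Also $q\to0$, since $v\to W$ in $L^2_{loc}$.

Let $r=c_0q^{-1/n}$ with $c_0$ small. Then $B_r\subset P$ and $|\Sigma\cap B_r|\le\langle r\rangle^{2n}q\le\frac12|B_r|$. It follows that $m\ge cr^{4-n}$. Splitting the integral at $|x|=r$,
$$\int_\Sigma|\phi|\langle x\rangle^{-n}\le C(r^2q+r^{2-n})\le Cr^{2-n}\le C(mq)^{1/2}.$$
This proves (4.8). Thus, for any $\varepsilon>0$,
$$|A_4|\le\varepsilon\mathcal N+C_\varepsilon\lambda^2d^2m+CY+o(\tau^{-a}).$$

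*The term $A_5$.* By Lemma 4.2(iii), $\int_{P^c}\zeta_0\le C\tau$ and
$$A_5\ge\int_{P^c}\big(v^p-C\tau^{-2}v-C\lambda d\,\tau^{-1}v\big)\zeta_0.$$
For $n\le5$, use $\lambda d\,\tau^{-1}\le\lambda^2d^2+\tau^{-2}$ and $v^p-C\tau^{-2}v\ge-C\tau^{-(n+2)/2}$. For $n=6$, where $p=2$, complete the square. In both cases $A_5\ge-C\tau^{-n/2}-C\lambda^2d^2m$.

Add the five estimates and absorb the small multiples of $\mathcal N$. ∎

The remaining negative term $\int_{B_2}N$ is absorbed after summing over all bubbles.

**Lemma 4.4.** *For every $\varepsilon>0$ there are $R$ and $C$ such that, for $t$ near $T$,*
$$\sum_j\lambda_j^{-a}\int_{B_2}N_j\le\varepsilon\sum_j\lambda_j^{-a}\mathcal N_j+Cd^2\sum_j\lambda_j^{2-a}.$$

*Proof.* **A linear estimate.** For every $\varepsilon_1>0$ there is $R\ge4$ such that every $\phi\in H^2(B_R)$ orthogonal to all the $\chi Z_i$ satisfies
$$\int_{B_2}\phi^2\le\varepsilon_1\int_{B_R}\langle x\rangle^{-4}\phi^2+R\int_{B_R}|L\phi|^2.\tag{4.9}$$
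If not, let $R\to\infty$ and normalize in $L^2(B_2)$. Interior elliptic estimates give a limit $\phi\ne0$ that is orthogonal to the $\chi Z_i$ and satisfies $L\phi=0$ and $\int\langle x\rangle^{-4}\phi^2<\infty$.

Expand $\phi$ in spherical harmonics. The components of degree $0$ and $1$ are regular at the origin, so they lie in the span of the $Z_i$. A component of degree $l\ge2$ behaves like $|x|^l$ or $|x|^{2-n-l}$ at infinity. Integrability excludes the first behaviour, and nondegeneracy excludes the second. Orthogonality now gives $\phi=0$, a contradiction.

We also have
$$L\phi+N=\Delta v+v^p,\qquad\|\Delta v+v^p\|_{L^2(B_R)}\le\lambda d.\tag{4.10}$$

**Clean bubbles.** Call a bubble *clean* at time $t$ if $\|\phi\|_{L^\infty(B_R)}\le\varepsilon_2$, where $\varepsilon_2\le1$. Then $N\le C\phi^2$ on $B_R$. By (4.7), (4.9) and (4.10),
$$\int_{B_2}N\le C(\varepsilon_1+R^{n-1}\varepsilon_2^2)\,\mathcal N+CR\lambda^2d^2.$$
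Choose $\varepsilon_1$, then $R$, then $\varepsilon_2$, so that the coefficient of $\mathcal N$ is at most $\varepsilon/2$.

**The other bubbles.** We claim that there is $c_*>0$ such that, if $t$ is near $T$ and bubble $i$ is not clean, then
$$\sum_j\lambda_j^{-a}\mathcal N_j\ge c_*\lambda_i^{-a}.\tag{4.11}$$
Take any sequence $t_k\to T$ at which $i$ is not clean, and rescale by $\lambda_i$ about $(\xi_i,t_k)$. The rescaled solutions are unbounded on $Q_{2R}$, since otherwise $v_i\to W$ uniformly on $B_R$.

Lemmas 2.1 and 4.1(c) give a much smaller bubble $j$, at distance $O(\lambda_i)$ and at a time within $O(\lambda_i^2)$ of $t_k$. By (4.2), along a subsequence, $\lambda_j/\lambda_i\to0$ and $(\xi_j-\xi_i)/\lambda_i\to z$ at the times $t_k$ themselves.

Write $\lambda_i^a\lambda_j^{-a}\mathcal N_j$ as an integral in the variables of bubble $i$. Along a further subsequence, the solution tends to $W$ almost everywhere, and the profile of bubble $j$ tends to $0$ almost everywhere. Fatou's lemma gives
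$$\liminf\lambda_i^a\lambda_j^{-a}\mathcal N_j\ge\int W^p|x-z|^{2-n}dx>0.$$
Since the sequence was arbitrary, (4.11) follows.

Finally, test (4.10) with $\chi(x/2)$. For any $\varepsilon_3>0$ and $t$ near $T$,
$$\int_{B_2}N_i\le C\lambda_id+o(1)\le\varepsilon_3+C_{\varepsilon_3}\lambda_i^2d^2.$$
Take $\varepsilon_3=\varepsilon c_*/2J$, use (4.11), and sum over all bubbles. ∎

### 4.4. Almost monotonicity

Fix $R$ so that Lemma 4.4 absorbs the term $C\int_{B_2}N$ of Lemma 4.3. Put $M_j=\beta\lambda_j^{2-a}m_j$ and $M=\sum_jM_j$. Note that $M=J$ when $n=6$.

**Proposition 4.5.** *If $t_0\le t_1$ and $T-t_1\ge(T-t_0)/2$, then*
$$F(t_1)-F(t_0)\ge-o(1)\max_{[t_0,t_1]}M\qquad(t_0\to T).$$

*Proof.* By (4.6) and Lemmas 4.3 and 4.4,
$$F'\ge-Cd^2M-C\sum_j\Big(\beta\lambda_j^{-a}(Y_j+\mathcal R_j)+|\beta'\Phi(\lambda_j)|\Big)-Ce^{-c/(T-t)}.\tag{4.12}$$
We first prove, for each bubble and all such $t_0,t_1$, the bound
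$$\int_{t_0}^{t_1}\frac{\beta(t)\lambda(t)^a}{(\lambda(t)^2+t_1-t)^a}\,dt\le CM(t_1).\tag{4.13}$$

Write $h=t_1-t$ and $\mu=\lambda(t_1)$. The values of $\beta$ on $[t_0,t_1]$ are comparable. For $h\le16\mu^2$, (4.2) shows that $\lambda(t)$ is comparable to $\mu$. This range contributes at most $C\beta\mu^{2-a}\le CM(t_1)$.

Now let $h>16\mu^2$ and $n\le5$. We have $\int_{B_{\lambda(t)}(\xi(t))}u(t)^p\ge c\lambda(t)^a$, and this ball lies in $B_{2\sqrt h}(\xi(t_1))$. So the heat flow of $u(t)^p$ after time $h$ is at least $c\lambda(t)^ah^{-n/2}$ on the annulus
$$\tfrac12\sqrt h\le|x-\xi(t_1)|\le\sqrt h.$$
The same holds for the Dirichlet heat flow, because $0$ is an interior point.

The quantity $M_j(t_1)$ is the integral of $u(t_1)$ against a nonnegative weight. By Lemma 4.2(ii), this weight is at least $c\beta h^{-a}$ on the annulus. Duhamel's formula therefore gives
$$M_j(t_1)\ge c\int_{h>16\mu^2}\beta\,\lambda(t)^ah^{-a}\,dt.$$

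If $n=6$, the one-dimensional Hardy inequality gives instead
$$\int_{h>16\mu^2}\frac{\lambda(t)^2}{h^2}\,dt\le C+2\int_{t_0}^{t_1}\frac{|\lambda(t)-\mu|^2}{h^2}\,dt\le C+8\int_{t_0}^{t_1}\dot\lambda^2\le C.$$
This proves (4.13).

We now integrate each term of (4.12) over $[t_0,t_1]$.

- The term $d^2M$ is controlled by (4.1).

- Cauchy–Schwarz gives $|y(\sigma)|^2\le C\sigma\int_t^{t+\lambda^2\sigma}d^2$. Hence
$$\beta\lambda^{-a}Y\le C\int_t^{(t+T)/2}d(s)^2\,\frac{\beta(t)\lambda(t)^a}{(\lambda(t)^2+s-t)^a}\,ds.$$
By Fubini and (4.13), its time integral is at most $C\int_{t_0}^{(t_1+T)/2}d(s)^2M(\min(s,t_1))\,ds$. This is $o(1)\max M$ by (4.1).

- For $n=3$, $\beta\lambda^{-a}\mathcal R=o(1)\beta\lambda^a(T-t)^{-a}$, which is controlled by (4.13). Also $|\beta'\Phi|\le\frac{CM}{m(T-t)}$, and $m\to\infty$.

- For $n\ge4$, $\beta'=0$ and $\beta\lambda^{-a}\mathcal R\le C\frac{\tau^{1-a}}m\cdot\frac M{T-t}$. The factor $\tau^{1-a}/m$ tends to $0$.

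- The exponential term is negligible. Indeed $u\ge c>0$ near $0$ for $t\ge T/2$, so $M\ge c(T-t)$. ∎

### 4.5. Conclusion

**The case $n\le5$.** We have $cM\le F\le CM$ near $T$. For $n=3,4$, this holds because $\int v\zeta_0=m+O(1)$ and $m\to\infty$.

For $n=5$, the negative part of $\zeta_0$ is supported in $B_2$. So $\int v\zeta_0^-\to\int W\bar\zeta_0^-$, while $\liminf\int v\zeta_0^+\ge\int W\bar\zeta_0^+$. The claim then follows from (4.4).

Apply Proposition 4.5 starting from the time at which $F$ is largest on $[t_0,t_1]$. This gives $F(t_1)\ge(1-o(1))F(t_0)$. Iterating over dyadic intervals,
$$F(t)\ge c_\varepsilon(T-t)^\varepsilon\qquad\text{for every }\varepsilon>0.$$

On the other hand, (2.3) gives $(G_{s-t}*u(t))(\xi_j(s))\le C(s-t)^{-a/2}$. Since $K$ is bounded and $\lambda_j\le\rho$, formula (4.5) yields
$$F(t)\le C\beta(t)(T-t)^{1-a/2}\le C(T-t)^{1/4}.$$
This is a contradiction.

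**The case $n=6$.** Here $M$ is constant, so Proposition 4.5 gives $F(t)\ge-o(|\log(T-t)|)$.

By (2.3), there are times $t\to T$ at which $\int_{B_{2\rho}}u^3\le C$. At these times, Hölder's inequality and Lemma 4.2(i) give $\int_Pv|\zeta_0|\le C(\log\tau)^{2/3}$. By Lemma 4.2(iii) and (2.4) on balls of radius $\rho$, we also have $\int_{P^c}v\zeta_0\le C$. Hence, at such times close to $T$,
$$F_j\le C(\log\tau_j)^{2/3}-\frac\gamma2\log\tau_j+\frac\gamma2\log(T-t)\le\frac\gamma2\log(T-t).$$
Since $\gamma>0$, this is again a contradiction.

So $u$ is tame, and Proposition 2.4 proves Theorem 1.1(B). ∎

## 5. Proof of the corollaries

**Corollary 1.2.** Comparison with the ODE gives $\|u(t)\|_\infty\ge\kappa\rho^{-a}$. Choose $t_k\to T$ and $x_k$ with $|u(x_k,t_k)|\ge\frac\kappa2\rho(t_k)^{-a}$. By Theorem 1.1, the gradient estimate and (2.3), we have $E_{(x_k,T)}\ge c$ up to time $t_k$.

Form $\tilde u$ and $x_0$ as in Proposition 2.4. The limiting energy of $\tilde u$ at $(x_0,T)$ is positive, so $w_\infty\ne0$ by (2.8). Lemma 2.3(iii) gives $\iint\tilde u_t^2=\infty$, and Fatou's lemma gives the same for $u$. The remaining claims follow from the energy identity and the Sobolev inequality. ∎

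**Corollary 1.3.** The set $\mathcal U$ is open in $L^\infty$ and contains $0$. Solutions starting in $\mathcal U$ have nonnegative energy at all times, whereas $\mathcal E(\alpha g)<0$ for large $\alpha$. Thus $0<\alpha^*<\infty$ and $\alpha^*g\notin\mathcal U$.

By continuous dependence, the solution with datum $\alpha^*g$ has nonnegative energy throughout its lifespan. By Corollary 1.2 it is global, and $\int_0^\infty\int u_t^2<\infty$.

Suppose $\|u(t_k)\|_\infty\le C$ along some sequence $t_k\to\infty$. For a small fixed $h>0$, a subsequence of $u(t_k+h)$ then converges uniformly to a steady state. In a convex domain this steady state is $0$, by Pohozaev's identity and unique continuation. Hence $\alpha^*g\in\mathcal U$, a contradiction. ∎
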